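\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem*{STcond}{$ST$ assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathbb X}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathsf m}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\vbeta}{\bs\beta}
\newcommand{\hbeta}{\hat{\bs\beta}}
\newcommand{\vth}{\bs\theta}
\newcommand{\vxi}{\bs\xi}
\newcommand{\vy}{\mathbf y}
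\newcommand{\vf}{\mathbf f}
\newcommand{\hf}{\hat{\mathbf f}}
\newcommand{\vg}{\bs g}
\newcommand{\vv}{\bs v}
\newcommand{\vu}{\bs u}
\newcommand{\vq}{\bs q}
\newcommand{\vz}{\bs z}
\newcommand{\vm}{\bs m}
\newcommand{\vd}{\bs d}
\newcommand{\vb}{\bs b}
\newcommand{\vZ}{\bs Z}
\newcommand{\vG}{\bs G}
\newcommand{\vB}{\bs B}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}

\title{Message passing meets the spectral threshold:\\ exact limits of efficient sparse regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the smallest risk of a polynomial time estimator in linear regression with i.i.d.\ Gaussian design, when the sample size $n=\delta p$ and the sparsity $s=\rho p$ are proportional to the dimension. Our main result is a reduction. For any bounded prior, an estimator that improves on Bayes approximate message passing by a constant yields a test that detects a centered negative spike in a Wishart matrix, given side information on its coordinates, strictly below the spectral threshold. The overhead is quasi-polynomial. We prove that this testing problem is hard for polynomials of degree linear in $p$. Assuming that it is hard for all quasi-polynomial time tests, message passing is optimal among efficient estimators, with the exact constant, for every bounded prior and all but countably many $\delta$. Under the same assumption, the efficient minimax risk over sparse vectors of arbitrarily large amplitude is $\sigma^2M(\rho)/(\delta-M(\rho))_+$ for estimation and $\sigma^2\min(1,M(\rho)/\delta)$ for prediction. Here $M(\rho)\sim2\rho\log(1/\rho)$ is the minimax risk in the sparse normal means model. For $2\rho<\delta\le M(\rho)$, exhaustive search has bounded estimation error and no efficient estimator does.
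\end{abstract}

\section{Introduction}

A basic question in high-dimensional statistics is how much accuracy is lost by requiring that an estimator be computable in polynomial time. For linear regression with an $s$-sparse parameter in $\R^p$, Bellec, Lecu\'e and Tsybakov \cite{BLT} showed that nothing is lost in the rate when the design is good enough: the Lasso and Slope estimators attain the minimax rate $(s/n)\log(p/s)$. For a design with i.i.d.\ standard normal entries, their conditions hold when $n\ge Cs\log(ep/s)$, see also \cite{SC}. Two questions remain even for this design. First, exhaustive search is stable with far fewer observations, and it is not known whether an efficient method can be. Second, the best risk of an efficient method is not known when $n$ is of order $s\log(p/s)$.

There is a precise conjecture that answers both questions. It says that, for a parameter with i.i.d.\ coordinates, no polynomial time estimator has smaller asymptotic error than the Bayes version of the Approximate Message Passing (AMP) algorithm \cite{DMM,KMSSZ,CM}. The error of AMP is known \cite{BM}, and it can be much larger than the Bayes risk \cite{RP,BKMMZ}.

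The rigorous evidence for this conjecture concerns restricted classes of methods. AMP is not outperformed by convex penalties \cite{CM} or by first order methods with a bounded number of iterations \cite{CMW}. In the related rank one matrix model, it is optimal among polynomials of bounded degree \cite{MW}, and thresholds for weak recovery are known for polynomials of growing degree \cite{SW}. For $s=o(p)$, hardness below $n\asymp s\log(p/s)$ is supported by the overlap gap property \cite{GZ} and by low degree bounds for detection \cite{FP}. Lower bounds obtained by reductions cover all efficient algorithms, but they address other situations. They concern estimators with sparse output \cite{ZWJ,LMW}, correlated designs \cite{KKMR,BDT,GVV}, weak signals or mixtures \cite{BB}, or sample sizes at which the parameter is not identifiable \cite{GVV}. To our knowledge, no reduction has been known that gives the error of AMP as a lower bound.

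In this paper, we give such a reduction. Its starting point is the detection of a planted direction of small variance in a Gaussian sample, that is, the negatively spiked Wishart model of \cite{BKW}. We allow side information on the coordinates of the spike, and we require that the spike be conditionally centered. This problem has an explicit spectral threshold. We show that any estimator improving on AMP can be turned into a test that works strictly below the threshold. No constant is lost, because the spectral threshold of the testing problem coincides with the stability condition of the AMP fixed point.

The reduction is unconditional. The lower bounds deduced from it are conditional on the hardness of the testing problem, stated in Section~\ref{sec:ST}. We do not derive this assumption from a worst case one, but we prove it for polynomials of degree up to $cp$. Under this assumption we obtain the following.
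\begin{itemize}
\item AMP is optimal among all efficient estimators, for estimation and for prediction. The estimators need not be sparse, stable or of any particular form.
\item The efficient minimax risk on classes of sparse vectors is given by an explicit formula. The phase transition found for AMP in \cite{DJM} is the limit of all efficient stable methods.
\item A sample size of order $s\log(p/s)$, which is sufficient in \cite{BLT}, is necessary for every efficient method, while a sample size of order $s$ is enough for exhaustive search.
\end{itemize}

\section{Statement of the problem and organization of the paper}

We observe $\X\in\R^{n\times p}$ and
\begin{equation}\label{eq:model}
\vy=\vf+\sigma\vxi,\qquad \vf=\X\vbeta^*,\qquad \vbeta^*=\vth/\sqrt p .
\end{equation}
The entries of $\X$ and $\vxi$ are i.i.d.\ $\cN(0,1)$ and independent of $\vth$. The noise level $\sigma>0$ and the ratio $\delta>0$ are fixed and known, $n=\lfloor\delta p\rfloor$, and $p\to\infty$. An estimator is a pair $(\hbeta,\hf)$ of possibly randomized functions of $(\X,\vy)$, valued in $\R^p$ and $\R^n$. Its estimation and prediction errors are
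\[
|\hbeta-\vbeta^*|_2^2\qquad\text{and}\qquad \|\hf-\vf\|_n^2=\frac1n|\hf-\vf|_2^2 .
\]
The first one is also the out-of-sample prediction error of $\hbeta$. In Sections~\ref{sec:amp} and~\ref{sec:main}, the coordinates of $\vth$ are i.i.d.\ with a known law $\pi$. We call $\pi$ a \emph{prior} if it has bounded support and is not a point mass. In Section~\ref{sec:minimax}, the vector $\vth$ is deterministic and sparse.

Running time is counted in operations on real numbers. Drawing a standard normal variable, or evaluating one of the scalar functions $\eta$ and $\mm$ defined below, counts as one operation. A procedure is called \emph{efficient} if it runs in time $\exp((\log p)^{O(1)})$ on every input. All our upper bounds for efficient procedures are attained in polynomial time.

Section~\ref{sec:amp} recalls the performance of AMP. Section~\ref{sec:ST} introduces the testing problem and proves a lower bound for it in the class of polynomials. Section~\ref{sec:main} contains the reduction and the optimality of AMP. Section~\ref{sec:minimax} deals with the minimax risk. The longer proofs are collected in the Appendix.

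\section*{Notation and preliminaries}

We write $B_0(s)$ for the set of vectors in $\R^p$ with at most $s$ non-zero coordinates, $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $\chi_k$ for the law of the norm of a standard normal vector in $\R^k$. Scalar functions are applied to vectors coordinatewise.

Let $\Theta\sim\pi$ and $Z\sim\cN(0,1)$ be independent. For $\gamma\ge0$ set $B_\gamma=\gamma\Theta+\sqrt\gamma Z$. Then $\E[\Theta|B_\gamma]=\eta(B_\gamma,\gamma)$, where
\[
\eta(b,\gamma)=\frac{\int xe^{bx-\gamma x^2/2}\,\pi(dx)}{\int e^{bx-\gamma x^2/2}\,\pi(dx)} .
\]
Define
\[
\mm(\gamma)=\mm_\pi(\gamma)=\E\Var(\Theta|B_\gamma),\qquad \omega(\gamma)=\E\big[\Var(\Theta|B_\gamma)^2\big].
\]
The function $\mm$ is continuously differentiable and $\mm'=-\omega$, cf.\ \cite{GWSV}. If $\pi$ is a prior supported by $[-K,K]$, then Jensen's inequality and differentiation of $\eta$ give
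\begin{equation}\label{eq:scalar}
0<\mm^2\le\omega\le K^4,\qquad 0<\partial_b\eta\le K^2,\qquad |\partial_\gamma\eta|\le K^3 .
\end{equation}
Finally, set
\[
\Psi(\gamma)=\gamma\big(\sigma^2+\mm(\gamma)\big),\qquad \Phi(r)=\frac{\sigma^2r}{\sigma^2+r},
\]
\[
\gamma_\delta=\min\{\gamma\ge0:\Psi(\gamma)=\delta\},\qquad \gamma_\delta^+=\inf\{\gamma\ge0:\Psi(\gamma)>\delta\}.
\]
The map $\delta\mapsto\gamma_\delta$ is increasing and $\gamma_\delta^+$ is its right limit. Hence $\gamma_\delta^+=\gamma_\delta$ for all but countably many $\delta$. The function $\Phi$ is increasing and $1$-Lipschitz on $[0,\infty)$.

\section{The risk of message passing}\label{sec:amp}

The following known result is the benchmark for our lower bounds. Its derivation from \cite{BM} is recalled in Appendix~\ref{app:upper}.

\begin{proposition}[\cite{BM}]\label{prop:amp}
Let $\pi$ be a prior and $\eps>0$. There is a polynomial time estimator such that, with probability tending to $1$,
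\[
|\hbeta-\vbeta^*|_2^2\le\mm(\gamma_\delta)+\eps,\qquad \|\hf-\vf\|_n^2\le\Phi(\mm(\gamma_\delta))+\eps .
\]
\end{proposition}

The estimator is Bayes AMP. Its iterates behave like observations of $\vth$ in Gaussian noise, with a signal-to-noise ratio that evolves according to
\begin{equation}\label{eq:SE}
\gamma\longmapsto\frac{\delta}{\sigma^2+\mm(\gamma)} .
\end{equation}
The iteration stops at the \emph{smallest} fixed point $\gamma_\delta$. For sparse priors there can be several fixed points, and the Bayes risk can correspond to a larger one \cite{RP,BKMMZ}. The question is whether an efficient estimator can pass the first fixed point.

\section{The spectral threshold assumption}\label{sec:ST}

Let $(V,G)$ be a pair of real random variables such that $V$ is bounded and $\E[V|G]=0$. Let $\sigma,\alpha>0$. Draw i.i.d.\ copies $(v_j,g_j)$, $j=1,\dots,p$, of $(V,G)$. We observe $\vg=(g_1,\dots,g_p)$ and a matrix $W$ with $N=\lfloor\alpha p\rfloor$ rows and $p$ columns. Given $(\vv,\vg)$, the rows of $W$ are i.i.d.\ with law
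\begin{equation}\label{eq:test}
\cN(0,I_p)\quad\text{under }\Q,\qquad\qquad
\cN\Big(0,\;I_p-\frac{\vv\vv^T}{|\vv|_2^2+p\sigma^2}\Big)\quad\text{under }\Pro .
\end{equation}
We say that the problem of testing $\Q$ against $\Pro$ is \emph{subcritical} if
\begin{equation}\label{eq:subcritical}
\alpha\,\E\big[\E[V^2|G]^2\big]<\big(\sigma^2+\E V^2\big)^2 .
\end{equation}

When $G$ is constant, \eqref{eq:test} is the negatively spiked Wishart model of \cite{BKW}, with a self-normalized spike of strength about $\lambda=\E V^2/(\sigma^2+\E V^2)$. Then \eqref{eq:subcritical} reads $\alpha\lambda^2<1$. This is the range in which the spike produces no outlier in the sample spectrum \cite{BS}. In \cite{BKW} it is conjectured that detection is then computationally hard, and low degree evidence is given. A sparse version is used in \cite{DKWB,KKMR,BDT}. We need the version in which the law of each coordinate depends on an observed label.

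\begin{STcond}
For every subcritical problem and every efficient test $\varphi$ valued in $\{0,1\}$, if $\Q(\varphi=1)\to0$ then $\Pro(\varphi=1)\to0$.
\end{STcond}

The one-sided form of this assumption is the computational analog of contiguity, cf.\ \cite{Li}. It is supported by the next proposition, which extends the low degree bound of \cite{BKW}.

\begin{proposition}\label{prop:lowdeg}
For every subcritical problem there exist $c,C>0$ such that, for all $p$ large enough,
\[
(\E_\Pro F)^2\le C\,\E_\Q F^2
\]
whenever $F(\vg,W)\in L_2(\Q)$ is a polynomial of degree at most $cp$ in $W$, with coefficients depending arbitrarily on $\vg$.
\end{proposition}

The proof is given in Appendix~\ref{app:lowdeg}. On the usual reading of such bounds, the problem requires time $\exp(p^{1-o(1)})$, which is much more than we assume. The general principle linking degree and running time has counterexamples \cite{BHJK}. For this reason we state the assumption only for the problem \eqref{eq:test}.

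\section{Optimality of message passing}\label{sec:main}

We now state the main result. It does not use the $ST$ assumption.

\begin{theorem}\label{thm:main}
Let $\pi$ be a prior, $\sigma>0$ and $0<\delta<\alpha$. Assume that $\Psi'(\gamma_\alpha)>0$, and set
\[
G=B_{\gamma_\alpha},\qquad V=\Theta-\E[\Theta|G],\qquad \mu=\mm(\gamma_\alpha).
\]
Then the problem \eqref{eq:test} defined by $(V,G,\sigma,\alpha)$ is subcritical. Let $\eps>0$, let $(\hbeta,\hf)$ be any estimator in the model \eqref{eq:model} with running time $T(p)$, and let $\mathsf p(p)$ be the probability of the event
\begin{equation}\label{eq:success}
\big\{|\hbeta-\vbeta^*|_2^2\le\mu-\eps\big\}\cup\big\{\|\hf-\vf\|_n^2\le\Phi(\mu)-\eps\big\}.
\end{equation}
Then there is a test $\varphi$ with running time $O\big(e^{(\log p)^5}(T(p)+p^3)\big)$ such that
\[
\Q(\varphi=1)\to0,\qquad \Pro(\varphi=1)\ge\mathsf p(p)-o(1).
\]
\end{theorem}

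Theorem~\ref{thm:main} is proved in Appendix~\ref{app:main}. Its first claim takes one line. We have $\E V^2=\mu$, $\E[\E[V^2|G]^2]=\omega(\gamma_\alpha)$ and $\alpha=\gamma_\alpha(\sigma^2+\mu)$, so that \eqref{eq:subcritical} is equivalent to
\begin{equation}\label{eq:stable}
\Psi'(\gamma_\alpha)=\sigma^2+\mu-\gamma_\alpha\,\omega(\gamma_\alpha)>0 .
\end{equation}
Thus the testing problem is subcritical exactly when the fixed point of the iteration is linearly stable.

The rest of the proof has three parts. First, we rotate the sample so that $\vy$ is supported by the first row. That row is then a noisy observation of $\vth$, and the other rows have a negative spike in the direction of $\vth$. This spike is not centered given the first row. We rotate again to isolate the direction of its conditional mean, which produces another noisy observation and a new conditional mean. After $O(\log p)$ rotations the mean is negligible, and the remaining rows are a sample from \eqref{eq:test}, up to a projection. The rotations are a version of the Gaussian conditioning technique of \cite{Bol,BM}.

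Second, we run this construction backwards, starting from $(\vg,W)$. The difficulty is that the $O(\log p)$ special rows depend on the unknown $\vth$. We couple them with a Gaussian channel whose final output is $\vg$. Given this channel, their law is within Kullback--Leibler divergence $O((\log p)^4)$ of a law that can be sampled without $\vth$. So they can be guessed in a quasi-polynomial number of trials. The slack $\alpha>\delta$ is what makes this divergence small.

Third, an estimator that satisfies \eqref{eq:success} provides a vector correlated with $\vv$, and we recognize it on held-out rows. Passing from estimation to detection by a hold-out is standard, see for instance \cite{DHSS}. Links between regression and spiked covariance models appear in \cite{BPP,BB,KKMR,BDT}.

\begin{corollary}\label{cor:main}
Let the $ST$ assumption hold. Let $\pi$ be a prior, $\sigma,\delta,\eps>0$. For every efficient estimator, with probability tending to $1$,
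\[
|\hbeta-\vbeta^*|_2^2>\mm(\gamma_\delta^+)-\eps\qquad\text{and}\qquad \|\hf-\vf\|_n^2>\Phi(\mm(\gamma_\delta^+))-\eps .
\]
In particular, both bounds of Proposition~\ref{prop:amp} are optimal for all but countably many $\delta$.
\end{corollary}

\begin{proof}
By Sard's theorem, $\Psi'(\gamma_\alpha)\ne0$ for almost every $\alpha$. Since $\Psi$ reaches the level $\alpha$ for the first time at $\gamma_\alpha$, we then have $\Psi'(\gamma_\alpha)>0$. As $\gamma_\alpha\to\gamma_\delta^+$ when $\alpha\downarrow\delta$, we can choose such an $\alpha>\delta$ with $\mm(\gamma_\alpha)\ge\mm(\gamma_\delta^+)-\eps/2$. Apply Theorem~\ref{thm:main} with $\eps/2$. The resulting test is efficient, so that $\mathsf p(p)\to0$ by the $ST$ assumption. It remains to use that $\Phi$ is $1$-Lipschitz.
\end{proof}

\begin{remark}
The $ST$ assumption is used only for the pairs $(V,G)$ of Theorem~\ref{thm:main}. One may assume only that no efficient test has both error probabilities tending to $0$. The same proof then shows that no efficient estimator improves on AMP by a constant with probability tending to $1$.
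\end{remark}

\begin{remark}
It is important that $\sigma$ is a positive constant, although it can be arbitrarily small. Without noise, lattice reduction recovers discrete signals from very few observations \cite{GZlattice}.
\end{remark}

\section{Minimax risk of efficient estimators}\label{sec:minimax}

Let $\rho\in(0,1)$ and $s=\lfloor\rho p\rfloor$. For $K>0$ consider the class
\[
B_0(s,K)=\big\{\vbeta\in B_0(s):\ \max_j|\beta_j|\le K/\sqrt p\big\}.
\]
Define
\[
M(\rho)=\sup\big\{\mm_\pi(1):\ \pi\text{ is a prior and }\pi(\{0\})\ge1-\rho\big\}.
\]
This is the minimax risk per coordinate in the sparse normal means model, and $M(\rho)\sim2\rho\log(1/\rho)$ as $\rho\to0$, cf.\ \cite{DJ,DJM}. Set
\[
R^*=\frac{\sigma^2M(\rho)}{\delta-M(\rho)}\quad\text{if }\delta>M(\rho),\qquad R^*=\infty\quad\text{otherwise}.
\]
With the convention $\Phi(\infty)=\sigma^2$ we have $\Phi(R^*)=\sigma^2\min(1,M(\rho)/\delta)$.

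\begin{theorem}\label{thm:minimax}
Let $\rho\in(0,1)$ and $\sigma,\delta>0$.
\begin{itemize}
\item[(i)] For all $K,\eps>0$ there is a polynomial time estimator such that
\[
\inf_{\vbeta^*\in B_0(s,K)}\Pro_{\vbeta^*}\Big(|\hbeta-\vbeta^*|_2^2\le R^*+\eps,\ \ \|\hf-\vf\|_n^2\le\Phi(R^*)+\eps\Big)\to1 .
\]
\item[(ii)] Let the $ST$ assumption hold. For every $r\in(0,R^*)$ there is $K>0$ such that every efficient estimator satisfies
\[
\sup_{\vbeta^*\in B_0(s,K)}\Pro_{\vbeta^*}\Big(|\hbeta-\vbeta^*|_2^2>r,\ \ \|\hf-\vf\|_n^2>\Phi(r)\Big)\to1 .
\]
\end{itemize}
\end{theorem}

Part (i) is essentially the minimax analysis of AMP in \cite{DJM}. A proof is included in Appendix~\ref{app:upper}. Part (ii) is new, and it holds a fortiori on the whole class $B_0(s)$.

\begin{proof}[Proof of part (ii)]
Set $\gamma_0=\delta/(\sigma^2+r)$. The inequality $r<R^*$ is equivalent to $r<M(\rho)/\gamma_0$. By scaling, there is a prior with $\pi(\{0\})\ge1-\rho$ and $\mm_\pi(\gamma_0)>r$. The map $\pi\mapsto\mm_\pi(\gamma_0)$ is an infimum of linear functionals, hence concave. So we can mix $\pi$ with a small mass at $0$ and assume that $\pi(\{0\})>1-\rho$. Then $\Psi(\gamma_0)>\delta$, which gives $\gamma_\delta^+\le\gamma_0$ and $\mm(\gamma_\delta^+)>r$. Let $\pi$ be supported by $[-K,K]$. Under this prior, $\vbeta^*\in B_0(s,K)$ with probability tending to $1$. The result follows from Corollary~\ref{cor:main} with $\eps$ small enough.
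\end{proof}

To compare with the rate of \cite{BLT}, take $\delta=2a\rho\log(1/\rho)$, so that $n\approx2as\log(p/s)$, and let $\rho\to0$. If $a>1$, then $R^*\to\sigma^2/(a-1)$. If $a<1$, then $R^*=\infty$ for small $\rho$. In other words, the estimation and prediction risks of the best efficient method are, to first order,
\[
\frac{2\sigma^2s\log(p/s)}{\big(n-2s\log(p/s)\big)_+}\qquad\text{and}\qquad\sigma^2\min\Big(1,\frac{2s\log(p/s)}{n}\Big).
\]
The pole of the first expression has a purely computational origin, as the next corollary shows.

\begin{corollary}\label{cor:gap}
Let $2\rho<\delta\le M(\rho)$. There is $C=C(\rho,\delta)$ such that the least squares estimator $\hbeta_0$ over $B_0(s)$ satisfies
\[
\sup_{\vbeta^*\in B_0(s)}\Pro_{\vbeta^*}\big(|\hbeta_0-\vbeta^*|_2^2>C\sigma^2\big)\to0 .
\]
Under the $ST$ assumption, for every efficient estimator and every $A>0$,
\[
\sup_{\vbeta^*\in B_0(s)}\Pro_{\vbeta^*}\big(|\hbeta-\vbeta^*|_2^2>A\sigma^2\big)\to1 .
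\]
\end{corollary}

\begin{proof}
The second claim is Theorem~\ref{thm:minimax}(ii). For the first one, let $C_0$ be such that $\|\X\|\le C_0\sqrt n$ with probability tending to $1$. The unit vectors of $B_0(2s)$ admit an $\eps$-net of cardinality at most $2^p(3/\eps)^{2s}$. For a fixed unit vector $\vu$ and $x>0$ we have $\Pro(|\X\vu|_2\le x\sqrt n)\le(\sqrt e\,x)^n$. Take $x=2C_0\eps$. Since $\delta>2\rho$, the union bound over the net tends to $0$ if $\eps$ is a small enough constant. Hence, with probability tending to $1$, we have $|\X\vu|_2\ge C_0\eps\sqrt n|\vu|_2$ for all $\vu\in B_0(2s)$. It remains to note that $|\X(\hbeta_0-\vbeta^*)|_2\le2\sigma|\vxi|_2$.
\end{proof}

The range of $\delta$ in Corollary~\ref{cor:gap} is non-empty for small $\rho$, and the ratio of its endpoints grows like $\log(1/\rho)$.

\appendix

\section{Preliminaries for the proofs}

\begin{lemma}\label{lem:rot}
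Let $\Sigma$ be a covariance matrix in $\R^d$, let $\bs a\in\R^d$ satisfy $\varsigma^2=\bs a^T\Sigma\bs a>0$, and set
\[
\bs\ell=\Sigma\bs a/\varsigma,\qquad \Sigma'=\Sigma-\bs\ell\bs\ell^T .
\]
Let $\Xi\in\R^{k\times d}$ have i.i.d.\ $\cN(0,\Sigma')$ rows, let $\chi\sim\chi_k$, and let $O$ be Haar distributed on the orthogonal group of $\R^k$, all independent. Then $O(\chi\bs e_1\bs\ell^T+\Xi)$ has i.i.d.\ $\cN(0,\Sigma)$ rows, where $\bs e_1$ is the first basis vector.
\end{lemma}

\begin{proof}
Given $O$, the matrix $O\Xi$ has the law of $\Xi$. It is therefore independent of $\chi O\bs e_1$, which is a standard normal vector in $\R^k$. So the rows are i.i.d.\ centered Gaussian with covariance $\bs\ell\bs\ell^T+\Sigma'=\Sigma$.
\end{proof}

\begin{lemma}\label{lem:guess}
For each $p$, let $\Omega$ be a random element and let $\nu_\Omega,\tilde\nu_\Omega$ be two conditional laws given $\Omega$. Assume that $\KL(\nu_\Omega\|\tilde\nu_\Omega)=o_P(L)$, where $L=L(p)\to\infty$. Given $\Omega$, let $U\sim\nu_\Omega$, and let $U_1,\dots,U_J$ be i.i.d.\ with law $\tilde\nu_\Omega$, where $J\ge e^{2L}$. Then, for any measurable set $\mathcal A$,
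\[
\Pro\big(\exists j:\ (\Omega,U_j)\in\mathcal A\big)\ge\Pro\big((\Omega,U)\in\mathcal A\big)-o(1).
\]
\end{lemma}

\begin{proof}
Fix $\Omega$ with finite divergence $\mathcal K$. Let $q$ and $\tilde q$ be the probabilities of the section of $\mathcal A$ under $\nu_\Omega$ and $\tilde\nu_\Omega$, and let $\ell=d\nu_\Omega/d\tilde\nu_\Omega$. Since $x\log(1/x)\le1$, we have $\int(\log\ell)_+\,d\nu_\Omega\le\mathcal K+1$. By Markov's inequality,
\[
q\le e^L\tilde q+(\mathcal K+1)/L .
\]
If $\tilde q\le e^{-3L/2}$, the first term on the right is at most $e^{-L/2}$. Otherwise $(1-\tilde q)^J\le\exp(-e^{L/2})\le e^{-L/2}$. In both cases,
\[
q\le1-(1-\tilde q)^J+e^{-L/2}+\min\big(1,(\mathcal K+1)/L\big).
\]
Take expectations.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

Subtracting the known vector $(\E\Theta)\X\bs1/\sqrt p$ from $\vy$, we may assume that $\pi$ is centered. Let it be supported by $[-K,K]$ with $K\ge1$. In this section we write
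\[
\gamma=\gamma_\alpha,\qquad \kappa=1-\delta/\alpha\in(0,1),\qquad S=p\sigma^2 .
\]
The constants $c,C>0$ depend only on $\pi,\sigma,\delta,\alpha,\eps$, and $p$ is large.

\subsection{An auxiliary Gaussian channel}

Define
\[
\Gamma_0=0,\qquad w_k=\sigma^2+\mm(\Gamma_k),\qquad \Gamma_{k+1}=\alpha/w_k .
\]
The map $x\mapsto\alpha/(\sigma^2+\mm(x))$ is strictly increasing and exceeds $x$ on $[0,\gamma)$. It fixes $\gamma$, and its derivative at $\gamma$ is less than $1$ by \eqref{eq:stable}. Hence $\Gamma_k$ increases strictly to $\gamma$ at a geometric rate. Let $t\ge2$ be the smallest integer such that
\[
\gamma-\Gamma_{t-1}\le p^{-2}.
\]
Then $t=O(\log p)$. Set $\Delta_k=\Gamma_k-\Gamma_{k-1}$ for $1\le k\le t$ and $\Delta_{t+1}=\gamma-\Gamma_t$.

Let $\vZ_1,\dots,\vZ_{t+1}$ be i.i.d.\ $\cN(0,I_p)$ and independent of $\vth$. Define
\[
\vG_k=\sqrt{\Delta_k}\,\vth+\vZ_k,\qquad \vB_k=\sum_{l\le k}\sqrt{\Delta_l}\,\vG_l,\qquad \vg=\vB_{t+1},
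\]
\[
\vm_k=\eta(\vB_k,\Gamma_k)\quad(0\le k<t),\qquad \vm_*=\eta(\vg,\gamma),\qquad \vv=\vth-\vm_* .
\]
The pairs $(v_j,g_j)$ are i.i.d.\ copies of $(V,G)$. The statistic $\vB_k$ is sufficient for $\vth$ given $\vG_1,\dots,\vG_k$. Thus
\[
\vm_k=\E[\vth|\vG_1,\dots,\vG_k],\qquad \vm_*=\E[\vth|\vG_1,\dots,\vG_{t+1}].
\]
Moreover, the conditional law of $(\vG_k)_k$ given $(\vth,\vg)$ does not depend on $\vth$. It is the law of
\begin{equation}\label{eq:bridge}
\Big(\tilde\vZ_k+\frac{\sqrt{\Delta_k}}{\gamma}\Big(\vg-\sum_{l\le t+1}\sqrt{\Delta_l}\,\tilde\vZ_l\Big)\Big)_{k\le t+1},
\end{equation}
where the $\tilde\vZ_l$ are i.i.d.\ $\cN(0,I_p)$.

Given $\vth$ and the past, $\vm_k$ has a density for $k\ge1$. So $\vm_1,\dots,\vm_{t-1}$ are almost surely linearly independent. Let $\vu_1,\dots,\vu_{t-1}$ be their Gram--Schmidt orthonormalization. For $0\le k<t$ set
\[
P_k=I_p-\sum_{l\le k}\vu_l\vu_l^T,\qquad \vq_k=P_k\vth,\qquad \Lambda_k=|\vq_k|_2^2+S,\qquad \Sigma_k=P_k-\frac{\vq_k\vq_k^T}{\Lambda_k}.
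\]
For $1\le k<t$ set $a_k=\vth^T\vu_k$ and $e_k=w_{k-1}-w_k$, so that
\begin{equation}\label{eq:pyth}
\vq_{k-1}=\vq_k+a_k\vu_k,\qquad \Lambda_{k-1}=\Lambda_k+a_k^2 .
\end{equation}
To treat $k=0$ in the same way, we use the conventions $a_0=\sqrt p$, $e_0=1$, $\Lambda_{-1}=p$, $w_{-1}=1$. All the numbers $\Lambda_k/p$ and $w_k$ lie in a fixed compact subset of $(0,\infty)$, and $|a_k|\le K\sqrt p$. The definition of $\Gamma_{k+1}$ gives
\begin{equation}\label{eq:match}
\frac{\delta e_k}{w_{k-1}w_k}=(1-\kappa)\Delta_{k+1},\qquad 0\le k<t .
\end{equation}
We abbreviate $P=P_{t-1}$.

\begin{lemma}\label{lem:geom}
We have
\begin{equation}\label{eq:D}
D\triangleq\max_{0\le k<t}\Big(|a_k-\sqrt{pe_k}|+\frac{|\Lambda_k-pw_k|}{\sqrt p}\Big)=O_P(t^{3/2}),
\end{equation}
\begin{equation}\label{eq:centered}
\E|P\vm_*|_2^2\le C/p,\qquad \E|(I_p-P)\vv|_2^2\le Ct .
\end{equation}
\end{lemma}

\begin{proof}
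For $1\le k<t$ let $\vd_k=(\vm_k-\vm_{k-1})/\sqrt{e_k}$. The vectors $(\theta_j,d_{1,j},\dots,d_{t-1,j})$ are i.i.d.\ over $j$. By the martingale property,
\[
\E[d_{k,j}d_{l,j}]=\bs1_{\{k=l\}},\qquad \E[\theta_jd_{k,j}]=\sqrt{e_k}.
\]
From \eqref{eq:scalar} we get $e_k\ge\mu^2\Delta_k$ and $|m_{k,j}-m_{k-1,j}|\le K^2\sqrt{\Delta_k}\,|Z_{k,j}|+2K^3\Delta_k$. Since $\Delta_k\le\gamma$, it follows that $\E d_{k,j}^4\le C$ uniformly in $k$. Let $I+H$ be the Gram matrix of the vectors $\vd_k/\sqrt p$. Computing variances, we obtain
\[
\E\|H\|_F^2\le Ct^2/p,\qquad \E\sum_{k=1}^{t-1}\big(\vth^T\vd_k/\sqrt p-\sqrt{pe_k}\big)^2\le K^2t .
\]
Suppose that $\|H\|\le1/4$, which holds with probability tending to $1$. The projection of $\vd_k/\sqrt p$ on the span of $\vd_1,\dots,\vd_{k-1}$ has norm at most $2\|H\|$, and $\big||\vd_k|_2/\sqrt p-1\big|\le\|H\|$. The vector $\vu_k$ is the normalization of $P_{k-1}\vd_k$. Hence $|\vu_k-\vd_k/\sqrt p|_2\le C\|H\|$. As $|\vth|_2\le K\sqrt p$, we find $\max_k|a_k-\sqrt{pe_k}|=O_P(t)$. Next,
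\[
\Lambda_k-pw_k=\big(|\vth|_2^2-p\,\E\Theta^2\big)-\sum_{l=1}^k\big(a_l-\sqrt{pe_l}\big)\big(a_l+\sqrt{pe_l}\big).
\]
The first term is $O_P(\sqrt p)$. The sums $\sum_{l\ge1}a_l^2$ and $\sum_{l\ge1}pe_l$ are at most $K^2p$. By the Cauchy--Schwarz inequality, the second term is $O_P(t^{3/2}\sqrt p)$ uniformly in $k$. This proves \eqref{eq:D}.

Since $P\vm_{t-1}=0$,
\[
\E|P\vm_*|_2^2\le\E|\vm_*-\vm_{t-1}|_2^2=p\big(\mm(\Gamma_{t-1})-\mm(\gamma)\big)\le K^4/p .
\]
Finally, given $\vG_1,\dots,\vG_{t+1}$, the projector $I_p-P$ is fixed and has rank $t-1$, while $\vv$ has independent centered coordinates with variances at most $K^2$. This gives the last bound.
\end{proof}

\subsection{An exact representation of the sample}

Let $\zeta_k\sim\chi_{n-k}$ and $\vZ'_{k+1}\sim\cN(0,I_p)$, $0\le k<t$, be independent of each other and of all previous variables. Define
\begin{equation}\label{eq:true}
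\begin{gathered}
h_k=\zeta_k\sqrt{\frac{\Lambda_k}{\Lambda_{k-1}}},\qquad c_k=\frac{\zeta_ka_k}{\sqrt{\Lambda_{k-1}\Lambda_k}},\\
\vz_k=c_k\vq_k+\Sigma_k^{1/2}\big(\sqrt{1-\kappa}\,\vZ_{k+1}+\sqrt\kappa\,\vZ'_{k+1}\big).
\end{gathered}
\end{equation}
For a matrix $Y\in\R^{(n-t)\times p}$, let $A(h,\vz,Y)\in\R^{n\times(p+1)}$ be the matrix whose rows are, in this order,
\[
(\vz_0,\,h_0),\qquad (\vz_k-h_k\vu_k,\,0)\ \text{ for }1\le k<t,\qquad (Y_i,\,0)\ \text{ for }1\le i\le n-t .
\]
Let $O$ be an independent Haar distributed orthogonal $n\times n$ matrix.

\begin{lemma}\label{lem:repr}
Assume that, given all the other variables, the rows of $Y$ are i.i.d.\ $\cN(0,\Sigma_{t-1})$. Then $(\vth,\,O\,A(h,\vz,Y))$ has the same law as $(\vth,[\X,\vy])$ in the model \eqref{eq:model}.
\end{lemma}

\begin{proof}
Let $\mathcal F_k$ be generated by $\vth$ and by $\vZ_l,\vZ_l',\zeta_{l-1}$ for $1\le l\le k$. Let $\nu_0$ be the law of a row of $[\X,\vy]$ given $\vth$. For $k\ge1$, let $\nu_k$ be the law of $(\bs x,0)$ with $\bs x\sim\cN(0,\Sigma_{k-1})$. For $0\le k\le t$, let $A_k$ be the matrix whose first $k$ rows are those of $A(h,\vz,Y)$ and whose other $n-k$ rows are i.i.d.\ with law $\nu_k$ given $\mathcal F_k$. The pair $(\vth,OA_0)$ has the law of $(\vth,[\X,\vy])$, and $(\vth,OA_t)$ has the law of the pair in the statement. So it is enough to show that $OA_k$ and $OA_{k+1}$ have the same law given $\mathcal F_k$, for $0\le k<t$.

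The first $k$ rows, the law $\nu_k$, and the quantities $\vu_k,a_k,\vq_k,\Lambda_k,\Sigma_k$ are $\mathcal F_k$-measurable. Apply Lemma~\ref{lem:rot} conditionally on $\mathcal F_k$, with $\Sigma$ the covariance of $\nu_k$.

For $k=0$, take for $\bs a$ the last basis vector of $\R^{p+1}$. Then $\varsigma^2=\Lambda_0/p$ and $\bs\ell=(\vth/\sqrt{\Lambda_0},\sqrt{\Lambda_0/p})$, and $\Sigma'$ is the covariance of $\nu_1$.

For $k\ge1$, take $\bs a=(-\vu_k,0)$. By \eqref{eq:pyth},
\[
\Sigma_{k-1}\vu_k=\frac{\Lambda_k}{\Lambda_{k-1}}\vu_k-\frac{a_k}{\Lambda_{k-1}}\vq_k,\qquad \varsigma^2=\frac{\Lambda_k}{\Lambda_{k-1}},\qquad
\bs\ell=\Big(\frac{a_k\vq_k}{\sqrt{\Lambda_{k-1}\Lambda_k}}-\varsigma\vu_k,\ 0\Big).
\]
The upper left block of $\Sigma'$ annihilates $\vu_k$ and equals
\[
P_k-\Big(\frac1{\Lambda_{k-1}}+\frac{a_k^2}{\Lambda_{k-1}\Lambda_k}\Big)\vq_k\vq_k^T=\Sigma_k .
\]
So $\Sigma'$ is the covariance of $\nu_{k+1}$.

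The vector $\sqrt{1-\kappa}\,\vZ_{k+1}+\sqrt\kappa\,\vZ'_{k+1}$ is standard normal and independent of $\mathcal F_k$. Thus, in both cases, the last $n-k$ rows of $A_{k+1}$ have the conditional law of $\chi\bs e_1\bs\ell^T+\Xi$ in Lemma~\ref{lem:rot}. After an independent Haar rotation of these rows, $A_{k+1}$ has the conditional law of $A_k$. This rotation is absorbed by $O$.
\end{proof}

\subsection{Simulation without the signal}

We first replace $Y$ by data from the testing problem. Given all the previous variables, let $W_1$ have $n-t$ i.i.d.\ rows with the law \eqref{eq:test} under $\Pro$.

\begin{lemma}\label{lem:tv}
Replacing $Y$ by $W_1P$ changes the joint law of the variables in Lemma~\ref{lem:repr} by $o(1)$ in total variation.
\end{lemma}

\begin{proof}
Conditionally, the rows of $Y$ and of $W_1P$ are centered Gaussian with covariances $P-\bs r_1\bs r_1^T$ and $P-\bs r_2\bs r_2^T$, where
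\[
\bs r_1=\frac{P\vth}{\sqrt{|P\vth|_2^2+S}},\qquad \bs r_2=\frac{P\vv}{\sqrt{|\vv|_2^2+S}} .
\]
On the range of $P$, both covariances have eigenvalues in $[c,1]$. The Kullback--Leibler divergence between the two samples is therefore at most $Cn\|\bs r_1\bs r_1^T-\bs r_2\bs r_2^T\|_F^2\le Cn|\bs r_1-\bs r_2|_2^2$. The map $\bs x\mapsto\bs x/\sqrt{|\bs x|_2^2+S}$ is $S^{-1/2}$-Lipschitz, and $P\vth-P\vv=P\vm_*$. Comparing both vectors with $P\vv/\sqrt{|P\vv|_2^2+S}$, we get
\[
|\bs r_1-\bs r_2|_2\le\frac{|P\vm_*|_2}{\sqrt S}+\frac{|(I_p-P)\vv|_2^2}{S}.
\]
By \eqref{eq:centered}, the expectation of the right-hand side is $O(t/p)$. Pinsker's inequality bounds the total variation distance by $O(t/\sqrt p)$.
\end{proof}

Next, we replace \eqref{eq:true} by
\begin{equation}\label{eq:guess}
\tilde h_k=\zeta_k\sqrt{\frac{w_k}{w_{k-1}}},\qquad \tilde\vz_k=P_k\big(\sqrt{1-\kappa}\,\vG_{k+1}+\sqrt\kappa\,\vZ'_{k+1}\big).
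\end{equation}
These variables can be sampled from $\vG_1,\dots,\vG_t$ alone.

\begin{lemma}\label{lem:kl}
Conditionally on $(\vth,\vZ_1,\dots,\vZ_{t+1})$, the Kullback--Leibler divergence of the law of $(h_k,\vz_k)_{k<t}$ from the law of $(\tilde h_k,\tilde\vz_k)_{k<t}$ is $O_P(t^4)$.
\end{lemma}

\begin{proof}
Under both conditional laws, the pairs are independent over $k$ and take values in $(0,\infty)\times\operatorname{range}(P_k)$. We use the chain rule for each pair.

Let $x=(\Lambda_k/\Lambda_{k-1})/(w_k/w_{k-1})$. It lies in a fixed compact subset of $(0,\infty)$, and $|x-1|\le CD/\sqrt p$. The divergence between the laws of $h_k$ and $\tilde h_k$ is
\[
\frac{n-k}2\,(x-1-\log x)\le CD^2 .
\]

Given $h_k$, the vector $\vz_k$ is Gaussian with covariance $\kappa\Sigma_k$. The vector $\tilde\vz_k$ is independent of $\tilde h_k$ and Gaussian with covariance $\kappa P_k$. Set $\bar c_k=\sqrt{(1-\kappa)\Delta_{k+1}}$. The difference of their means is
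\[
\bs\tau_k=(c_k-\bar c_k)\vq_k+\sqrt{1-\kappa}\,\big(\Sigma_k^{1/2}-P_k\big)\vZ_{k+1}.
\]
On the range of $P_k$, all eigenvalues of $\Sigma_k$ equal $1$, except possibly one, which is $\lambda=S/\Lambda_k\in[c,1]$. The divergence between the two Gaussian laws is thus
\[
\frac{|\bs\tau_k|_2^2}{2\kappa}+\frac{\lambda-1-\log\lambda}{2}\le C\big(1+p(c_k-\bar c_k)^2+\psi_k\big),\qquad \psi_k\triangleq\big|(\Sigma_k^{1/2}-P_k)\vZ_{k+1}\big|_2^2 .
\]
By \eqref{eq:match}, $\bar c_k=\sqrt{\delta e_k/(w_{k-1}w_k)}$. Comparing with the definition of $c_k$ yields
\[
\sqrt p\,|c_k-\bar c_k|\le C\big(|\zeta_k-\sqrt{\delta p}|+D\big).
\]
Moreover, $\E(\zeta_k-\sqrt{\delta p})^2\le C$, because $\E(\zeta_k-\sqrt{n-k})^2\le2$ and $|n-k-\delta p|\le t$. Altogether, the divergence is at most $C(t+tD^2+\sum_{k<t}\psi_k)$. The matrix $\Sigma_k^{1/2}-P_k$ has rank at most one and norm at most one, and it is independent of $\vZ_{k+1}$. So $\E\psi_k\le1$, and \eqref{eq:D} completes the proof.
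\end{proof}

\subsection{The test}

Given $(\vg,W)$, let $W_1$ consist of the first $n-t$ rows of $W$, and let $W_2$ consist of its last $n'=N-n\ge cp$ rows. Draw $\vG_1,\dots,\vG_{t+1}$ once according to \eqref{eq:bridge}, and compute the vectors $\vm_*$ and $\vu_k$. Then repeat the following steps independently $J=\lceil e^{(\log p)^5}\rceil$ times.
\begin{enumerate}
\item Draw $(\tilde h,\tilde\vz)$ according to \eqref{eq:guess}, and draw a Haar distributed matrix $O$.
\item Run the estimator on $[\tilde\X,\tilde\vy]=O\,A(\tilde h,\tilde\vz,W_1P)$. Let $(\hbeta,\hf)$ be its output, and let $\hat\vb$ be the vector of the last $n-t$ coordinates of $O^T\hf$.
\item Record the two candidates $\sqrt p\,\hbeta-\vm_*$ and $W_1^T\hat\vb$.
\end{enumerate}
Set $\varphi=1$ if some candidate $\hat\vv\ne0$ satisfies
\begin{equation}\label{eq:reject}
|W_2\hat\vv|_2^2\le(1-c_*)\,n'\,|\hat\vv|_2^2 ,
\end{equation}
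where the constant $c_*\in(0,1/2)$ is chosen below. The running time is as claimed.

\medskip\noindent\emph{Behavior under $\Q$.} The candidates are independent of $W_2$. For each of them, \eqref{eq:reject} has probability at most $\exp(-c_*^2n'/4)$ by the chi-square tail bound. The union bound over $2J$ candidates gives $\Q(\varphi=1)\to0$.

\medskip\noindent\emph{Behavior under $\Pro$.} Set $\vth=\vv+\vm_*$. Then $\vth$ and the $\vG_k$ have the joint law of the auxiliary channel. Call a trial successful if \eqref{eq:success} holds with $\vbeta^*=\vth/\sqrt p$ and $\vf=\tilde\X\vbeta^*$. If $(\tilde h,\tilde\vz)$ were replaced by $(h,\vz)$, a trial would be successful with probability $\mathsf p(p)+o(1)$, by Lemmas~\ref{lem:repr} and~\ref{lem:tv}. Apply Lemma~\ref{lem:guess} with $\Omega=(\vth,\vZ_1,\dots,\vZ_{t+1},W_1)$ and $L=(\log p)^5/2$, where $U$ consists of the special rows, the matrix $O$ and the randomness of the estimator. Its condition holds by Lemma~\ref{lem:kl}. We conclude that some trial is successful with probability at least $\mathsf p(p)-o(1)$.

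Set $\vb=W_1P\vth/\sqrt p$. The following relations involve only $\Omega$:
\begin{equation}\label{eq:typical}
\frac{|\vv|_2^2}{p}=\mu+o_P(1),\qquad |P\vth-\vv|_2=o_P(\sqrt p),\qquad \frac{|\vb|_2^2}{n}=\Phi(\mu)+o_P(1).
\end{equation}
The first is the law of large numbers and the second follows from \eqref{eq:centered}. For the third, the coordinates of $\vb$ are conditionally i.i.d.\ centered Gaussian with variance
\[
\frac1p\Big(|P\vth|_2^2-\frac{(\vv^TP\vth)^2}{|\vv|_2^2+S}\Big)=\mu-\frac{\mu^2}{\mu+\sigma^2}+o_P(1)=\Phi(\mu)+o_P(1).
\]
Also, $\|W_1\|\le C\sqrt p$ with probability tending to $1$, since the rows of $W_1$ have covariance at most $I_p$.

We use the following elementary fact. If $|\bs x-\bs x'|_2^2\le|\bs x'|_2^2-\lambda$ with $\lambda>0$, then $\bs x\ne0$ and
\begin{equation}\label{eq:elem}
\bs x^T\bs x'\ge(|\bs x|_2^2+\lambda)/2\ge\sqrt\lambda\,|\bs x|_2 .
\end{equation}
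Outside an event of probability $o(1)$ depending only on $\Omega$, every successful trial falls in one of two cases.
\begin{itemize}
\item[(i)] \emph{Case $|\hbeta-\vbeta^*|_2^2\le\mu-\eps$.} The candidate $\hat\vv=\sqrt p\,\hbeta-\vm_*$ satisfies $|\hat\vv-\vv|_2^2\le|\vv|_2^2-\eps p/2$. By \eqref{eq:elem}, $\hat\vv\ne0$ and $\hat\vv^T\vv\ge\sqrt{\eps p/2}\,|\hat\vv|_2$.
\item[(ii)] \emph{Case $\|\hf-\vf\|_n^2\le\Phi(\mu)-\eps$.} The last $n-t$ coordinates of $O^T\vf$ form the vector $\vb$. Hence $|\hat\vb-\vb|_2^2\le|\vb|_2^2-\eps n/2$. By \eqref{eq:elem}, the candidate $\hat\vv=W_1^T\hat\vb$ satisfies
\[
\hat\vv^TP\vth=\sqrt p\;\hat\vb^T\vb\ge\sqrt{\eps np/2}\,|\hat\vb|_2>0 .
\]
Since $|\hat\vv|_2\le C\sqrt p\,|\hat\vb|_2$, relation \eqref{eq:typical} gives $\hat\vv^T\vv\ge c\sqrt p\,|\hat\vv|_2$.
\end{itemize}
As $|\vv|_2^2+S\le(4K^2+\sigma^2)p$, there is a constant $c_*\in(0,1/2)$ such that, in both cases,
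\[
(\hat\vv^T\vv)^2\ge2c_*\,|\hat\vv|_2^2\,\big(|\vv|_2^2+S\big).
\]
Take such a candidate from the first successful trial. Given $\Omega$ and all the trials, the rows of $W_2$ are still i.i.d.\ with the law \eqref{eq:test}. So $|W_2\hat\vv|_2^2/|\hat\vv|_2^2$ is at most $1-2c_*$ times a chi-square variable with $n'$ degrees of freedom. Thus \eqref{eq:reject} holds with conditional probability $1-o(1)$, and $\Pro(\varphi=1)\ge\mathsf p(p)-o(1)$. \qed

\section{Proofs of the upper bounds}\label{app:upper}

We use the following special case of \cite[Theorems 1 and 2]{BM}, written in our normalization. A \emph{scheme} is a finite sequence $\eta_1,\dots,\eta_k$ of smooth bounded Lipschitz functions on $\R$. Starting from $\vth^0=0$ and $\vz^0=\vy$, it computes
\[
\bs x^l=\vth^{l-1}+\frac{\sqrt p}{n}\X^T\vz^{l-1},\qquad \vth^l=\eta_l(\bs x^l),\qquad
\vz^l=\vy-\frac{\X\vth^l}{\sqrt p}+\frac{\vz^{l-1}}{n}\sum_{j=1}^p\eta_l'(x_j^l).
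\]
Assume that $\vth\in[-K,K]^p$ and that its empirical law converges weakly to $\nu$. With $\Theta\sim\nu$, define
\[
r_0(\nu)=\E\Theta^2,\qquad r_l(\nu)=\E\Big(\eta_l\Big(\Theta+\sqrt{(\sigma^2+r_{l-1}(\nu))/\delta}\;Z\Big)-\Theta\Big)^2 .
\]
Then, for every $a\in\R$, we have in probability
\begin{equation}\label{eq:BM}
\begin{gathered}
\frac{|\vth^k-\vth|_2^2}{p}\to r_k(\nu),\qquad \|\vz^k\|_n^2\to\sigma^2+r_k(\nu),\\
\|\sigma\vxi-a\vz^k\|_n^2\to(1-a)^2\sigma^2+a^2r_k(\nu).
\end{gathered}
\end{equation}
For $R\ge0$ consider the estimator
\begin{equation}\label{eq:est}
\hbeta=\vth^k/\sqrt p,\qquad \hf=\vy-\frac{\sigma^2}{\sigma^2+R}\,\vz^k .
\end{equation}
If $r_k(\nu)<R+\eps$, then by \eqref{eq:BM} its limiting errors are less than $R+\eps$ and $\Phi(R)+\eps$.

\begin{proof}[Proof of Proposition~\ref{prop:amp}]
Take $\eta_l(x)=\eta(\gamma^{(l)}x,\gamma^{(l)})$ with $\gamma^{(l)}=\delta/(\sigma^2+r_{l-1}(\pi))$. Then $r_l(\pi)=\mm(\gamma^{(l)})$. Since $r_0(\pi)\ge\mm(0)$ and the map \eqref{eq:SE} is increasing, $\gamma^{(l)}$ increases to $\gamma_\delta$. Choose $k$ such that $r_k(\pi)<\mm(\gamma_\delta)+\eps$, and use \eqref{eq:est} with $R=\mm(\gamma_\delta)$.
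\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimax}(i)]
If $R^*=\infty$, take $\hbeta=0$ and $\hf=\vy$. Let $\delta>M(\rho)$, and let $\mathcal P$ be the weakly compact set of laws on $[-K,K]$ with mass at least $1-\rho$ at $0$. For a prior $\pi\in\mathcal P$, scaling gives $\mm_\pi(\gamma)\le M(\rho)/\gamma$. So $R=\mm_\pi(\gamma_\delta)$ satisfies $R\le M(\rho)(\sigma^2+R)/\delta$, that is, $R\le R^*$. By the previous proof, for every $\pi\in\mathcal P$ there is a scheme with $r_k(\pi)<R^*+\eps$. (For the point mass at $0$, take $\eta_1=0$.) For a fixed scheme, $\nu\mapsto r_k(\nu)$ is weakly continuous. By compactness, there is a finite list of schemes such that, for each $\nu\in\mathcal P$, one of them has $r_k(\nu)<R^*+\eps$.

Run all the schemes of the list, select one with the smallest final value of $\|\vz^k\|_n$, and use \eqref{eq:est} with $R=R^*$. Any sequence of parameters in $B_0(s,K)$ has a subsequence along which the empirical law of $\vth$ converges to some $\nu\in\mathcal P$. Along it, by \eqref{eq:BM}, the selected scheme minimizes $r_k(\nu)$ over the list with probability tending to $1$. The uniform claim follows.
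\end{proof}

\section{Proof of Proposition~\ref{prop:lowdeg}}\label{app:lowdeg}

Set $\omega=\E[\E[V^2|G]^2]$ and $w=\sigma^2+\E V^2$. We may assume that $\omega>0$, since otherwise $\Pro=\Q$. For $|\vu|_2<1$, let $L_{\vu}$ be the likelihood ratio of $N$ i.i.d.\ $\cN(0,I_p-\vu\vu^T)$ rows with respect to standard normal rows. For one row $\bs x$, its Hermite components have even degree. The one of degree $2j$ is
\[
\frac{(-|\vu|_2^2/2)^j}{j!}\,\mathrm{He}_{2j}\big(\bs x^T\vu/|\vu|_2\big).
\]
The inner product of these components for $\vu$ and $\vu'$ equals $\binom{2j}{j}4^{-j}(\vu^T\vu')^{2j}$, and $\sum_j\binom{2j}j4^{-j}x^j=(1-x)^{-1/2}$. Taking the product over the rows, the components of total degree $2j$ of $L_{\vu}$ and $L_{\vu'}$ have inner product $A_j(\vu^T\vu')^{2j}$, where $A_j$ is the coefficient of $x^j$ in $(1-x)^{-N/2}$. This computation is from \cite{BKW}.

Let $\vv,\vv'$ be independent copies of the spike given $\vg$. Set $\vu=\vv/\sqrt{|\vv|_2^2+p\sigma^2}$, and define $\vu'$ in the same way. By the Cauchy--Schwarz inequality, the claim holds with any constant
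\[
C\ge\sum_{j\le cp/2}A_j\,\E(\vu^T\vu')^{2j}.
\]
We show that this sum is bounded. For $j\ge1$ we have
\begin{equation}\label{eq:Aj}
A_j\le\sum_{i\le j}A_i=\frac1{j!}\prod_{i=1}^j\Big(\frac N2+i\Big)\le\Big(\frac{e(N+2j)}{2j}\Big)^j .
\end{equation}
By \eqref{eq:subcritical}, we can fix $\tau\in(0,1)$ such that
\[
\varrho\triangleq\frac{(\alpha+\tau)(1+\tau)\,\omega}{(1-\tau)^2w^2}<1 .
\]

The variable $T=\vv^T\vv'$ is a sum of $p$ i.i.d.\ bounded centered variables with variance $\omega$. So there is $\lambda_0>0$ such that $\E e^{\lambda T}\le\exp((1+\tau)p\omega\lambda^2/2)$ for $|\lambda|\le\lambda_0$. Use the inequality $x^{2j}\le(2j/(e\lambda))^{2j}e^{\lambda|x|}$ with $\lambda^2=2j/((1+\tau)p\omega)$. This value of $\lambda$ is admissible for all $1\le j\le cp/2$ if $c$ is small, and it gives
\[
\E T^{2j}\le2\big(2j(1+\tau)p\omega/e\big)^j .
\]
Let $\mathcal E$ be the event that both $|\vv|_2^2+p\sigma^2$ and $|\vv'|_2^2+p\sigma^2$ are at least $(1-\tau)pw$. If $c\le\tau$, the last display and \eqref{eq:Aj} imply
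\[
A_j\,\E\big[(\vu^T\vu')^{2j}\bs1_{\mathcal E}\big]\le2\varrho^{\,j},
\]
which is summable. By Hoeffding's inequality, $\Pro(\mathcal E^c)\le2e^{-c_1p}$ with $c_1>0$ not depending on $c$. On $\mathcal E^c$ we use $|\vu^T\vu'|\le1$. By \eqref{eq:Aj}, the contribution of $\mathcal E^c$ to the sum is at most
\[
2\exp\Big(-c_1p+\frac{cp}2\log\frac{e(\alpha+c)}{c}\Big),
\]
which is bounded if $c$ is small enough. \qed

\end{document}
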